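\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}[definition]{Example}
\theoremstyle{plain}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{result}[definition]{Result}
\newtheorem{corollary}[definition]{Corollary}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\OM}{\Omega}
\newcommand{\bdy}{\partial}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\hol}{\operatorname{Hol}}
\newcommand{\eps}{\varepsilon}
\newcommand{\done}{\hfill$\blacktriangleleft$\smallskip}

\begin{document}
\title[Visibility and boundary extension]{Visibility, analytic discs and a Carath\'eodory extension theorem in several variables}
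\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study biholomorphisms between bounded pseudoconvex domains in $\C^d$ whose boundaries are of class $C^{1,\alpha}$ for some $\alpha>0$. We prove the following.
\begin{itemize}
\item[(i)] If one of the two domains is a weak visibility domain, or merely has no analytic disc in its boundary, then every biholomorphism extends to a bi-H\"older homeomorphism of the closures. The same holds if one of them has Diederich--Forn\ae ss index one.
\item[(ii)] With no condition of this kind, a biholomorphism that extends continuously is automatically a bi-H\"older homeomorphism of the closures.
\item[(iii)] Visibility, weak visibility and the absence of boundary discs are biholomorphic invariants within this class of domains.
\end{itemize}
No convexity, finite type, Gromov hyperbolicity or estimate of the Kobayashi metric is assumed.
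\end{abstract}

\maketitle

\section{Introduction and statement of results}

Carath\'eodory proved that a conformal map between Jordan domains extends to a homeomorphism of the closures. In several variables the analogous statement fails even for piecewise smooth boundaries \cite{Fridman}. The classical positive results begin with strongly pseudoconvex domains and with real-analytic pseudoconvex domains \cite{DF79}; see the survey \cite{PSS}. They depend on a rate at which an invariant metric blows up at the boundary of the target.

One aim of the theory of visibility for the Kobayashi distance, initiated by Bharali and Zimmer \cite{BZ}, is to replace such rates by a qualitative condition. In the extension theorems of that theory, visibility of the target is paired with a hypothesis of hyperbolic type on the source. Chandel, Gorai, Maitra and Sarkar \cite{CGMS} showed that in the plane both hypotheses follow from topological conditions on the boundaries. In particular, a conformal map from a bounded planar domain with regular boundary onto a weak visibility domain extends continuously. Their proof uses the divergence of Gromov products at each boundary point of the source, which they derive from the Riemann mapping theorem.

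This paper proves such a theorem in every dimension, for pseudoconvex domains with $C^{1,\alpha}$ boundary. The only feature of visibility that is needed turns out to be the absence of analytic discs in the boundary. This qualitative condition, imposed on just one of the two domains, yields H\"older estimates in both directions.

We recall the relevant notions. An \emph{analytic disc} in a set is a nonconstant holomorphic map from the unit disc $\D$ into that set. We write $\delta_\OM$ for the signed distance to $\bdy\OM$, positive in $\OM$.

\begin{definition}[\cite{BZ,CGMS}]
Let $\OM\subset\C^d$ be a bounded domain with Kobayashi distance $\mathsf k_\OM$. A \emph{$(1,\kappa)$-almost-geodesic} is an absolutely continuous curve $\sigma$ in $\OM$ whose Kobayashi--Royden speed is at most $1$ almost everywhere and which satisfies $\mathsf k_\OM(\sigma(s),\sigma(t))\geq|s-t|-\kappa$. We call $\OM$ a \emph{weak visibility domain} if, for each $\kappa>0$ and all distinct $p,q\in\bdy\OM$, some compact subset of $\OM$ meets every $(1,\kappa)$-almost-geodesic that starts close enough to $p$ and ends close enough to $q$.
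\end{definition}

\noindent A \emph{visibility domain} satisfies the same condition for the $(\lambda,\kappa)$-almost-geodesics of \cite{BZ}, for every $\lambda\geq1$.

\begin{definition}
A number $\gamma\in(0,1]$ is an \emph{exponent} for $\OM$ if some plurisubharmonic function on $\OM$ is comparable to $-\delta_\OM^\gamma$. We say that $\OM$ has \emph{Diederich--Forn\ae ss index one} if every $\gamma\in(0,1)$ is an exponent.
\end{definition}

\subsection{Extension of biholomorphisms}
Our main result is:

\begin{theorem}\label{T:main}
Let $\OM_1,\OM_2\subset\C^d$ be bounded pseudoconvex domains with $C^{1,\alpha}$ boundaries, where $0<\alpha\leq1$. Suppose that at least one of the two domains has at least one of the following properties:
\begin{itemize}
\item[(i)] it is a weak visibility domain;
\item[(ii)] its boundary contains no analytic disc;
\item[(iii)] it has Diederich--Forn\ae ss index one.
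\end{itemize}
Then every biholomorphism $f:\OM_1\to\OM_2$ extends to a homeomorphism $\overline{\OM}_1\to\overline{\OM}_2$, and both $f$ and $f^{-1}$ are H\"older continuous.
\end{theorem}

The same argument shows that there is no intermediate boundary behaviour between continuity and bi-H\"older equivalence.

\begin{theorem}\label{T:equiv}
Let $f:\OM_1\to\OM_2$ be a biholomorphism between bounded pseudoconvex domains with $C^{1,\alpha}$ boundaries. The following are equivalent:
\begin{itemize}
\item[(a)] $f$ extends to a bi-H\"older homeomorphism of the closures;
\item[(b)] $f$ extends continuously to $\overline{\OM}_1$;
\item[(c)] $\delta_{\OM_1}(z)\|Df(z)\|\to0$ as $z\to\bdy\OM_1$.
\end{itemize}
\end{theorem}

\subsection{Invariance of visibility}
Visibility refers to the Euclidean boundary, so it is not a biholomorphic invariant in general. For instance, it fails for simply connected planar domains whose boundary is not locally connected \cite{BNT,CGMS}. A small amount of regularity restores invariance.

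\begin{corollary}\label{C:inv}
Among bounded pseudoconvex domains with $C^{1,\alpha}$ boundary, each of the following is preserved by biholomorphisms: being a visibility domain, being a weak visibility domain, and having no analytic disc in the boundary.
\end{corollary}

Here is an outline of the proof. Near a boundary point, translation along the complex normal line is an approximate symmetry of the domain. We show that the translations of $\OM_1$ and those of $\OM_2$, transported by $f$, almost commute.

Section~\ref{S:discs} explains how to translate a whole holomorphic disc lying near the boundary. In Section~\ref{S:transl}, an inequality in the spirit of Julia's lemma shows that translations of $\OM_2$ do not lower the suitably normalized distance to $\bdy\OM_1$. The commutator of the two translations can therefore be applied to a disc a very large number of times. As in H.~Cartan's uniqueness theorem, boundedness then forces the commutator to be small. It follows that $(Df)^{-1}$ is nearly constant along the normals of $\OM_1$, up to a scalar factor. Section~\ref{S:ext} deduces the results above and compares them with earlier work, and Section~\ref{S:ex} gives examples.

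\section{Preliminaries}

From now on $\OM$, $\OM_1$ and $\OM_2$ are bounded pseudoconvex domains with $C^{1,\alpha}$ boundaries, $f:\OM_1\to\OM_2$ is a biholomorphism, and $g=f^{-1}$. A subscript $j$ marks an object attached to $\OM_j$. Positive constants are denoted by $c$ and $C$.

\subsection{The boundary distance}
Write $\delta=\delta_\OM$, and let $\nu_p$ be the inward unit normal at $p\in\bdy\OM$. Normalizing the complex gradient of a defining function gives an $\alpha$-H\"older field $\n$ of unit row vectors near $\bdy\OM$. It satisfies $\n(p)\nu_p=1$ and
\begin{equation}\label{E:taylor}
\delta(z+v)=\delta(z)+\re\big(\n(z)v\big)+O\big((|\delta(z)|+|v|)^{1+\alpha}\big).
\end{equation}

\begin{result}[Harrington \cite{Harrington}]
Every bounded pseudoconvex domain with Lipschitz boundary has an exponent.
\end{result}

If $\gamma$ is an exponent, so is every smaller positive number. Fix a common exponent $\gamma$ for $\OM_1$ and $\OM_2$. Pull back the two plurisubharmonic functions by $f$ and $g$, and apply the Hopf lemma, which is valid on $C^{1,\alpha}$ domains. This gives
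\begin{equation}\label{E:power}
c\,\delta_1(z)^{1/\gamma}\leq\delta_2(f(z))\leq C\,\delta_1(z)^\gamma .
\end{equation}

Let $\rho_\Delta$ denote the pseudohyperbolic distance of a disc $\Delta$.

\begin{lemma}\label{L:harnack}
Let $\gamma$ be any exponent for $\OM$. For every holomorphic $\Phi:\Delta\to\OM$ and all $a,b\in\Delta$,
\[
\delta(\Phi(b))^\gamma\geq c\,\frac{1-\rho_\Delta(a,b)}{\log\big(C/\delta(\Phi(a))\big)}\;\delta(\Phi(a))^\gamma .
\]
\end{lemma}

\begin{proof}
We may take $\Delta=\D$ and $a=0$. As $\OM$ is bounded, $\delta\circ\Phi\geq\delta(\Phi(0))/2$ on $\{|\zeta|\leq c\,\delta(\Phi(0))\}$. The function $(\delta\circ\Phi)^\gamma$ is comparable to a positive superharmonic function. Compare the latter with a multiple of $\log(1/|\zeta|)$ on the remaining annulus.
\end{proof}

\subsection{Asymptotic conventions}\label{SS:asy}
A parameter $T$ will tend to infinity along a sequence. The domains and $f$ are fixed, but all other data may depend on $T$. Borrowing the vocabulary of Colombeau algebras, we call a quantity
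\begin{itemize}
\item \emph{moderate} if it is $O(T^N)$ for some $N$;
\item \emph{negligible} if it is $O(T^{-N})$ for every $N$.
\end{itemize}
We write $A\simeq B$ if $A-B$ is negligible. For functions these bounds are uniform. Inequalities are asserted for large $T$.

A point $z\in\OM$ is \emph{admissible} if $\delta(z)$ is negligible and $\log(1/\delta(z))=T^{o(1)}$. By \eqref{E:power}, $f$ and $g$ preserve admissibility.

An estimate proved for every sequence of data is uniform in the data, since one may select a nearly worst case for each $T$. In the same way we obtain the following principle.
\begin{itemize}
\item[(U)] Suppose that a property of the pair $(T,z)$ holds for large $T$ along every sequence of admissible points. Then there is a $K$ such that it holds whenever $T\geq K$ and $K\log T\leq\log(1/\delta(z))\leq T^{1/K}$.
\end{itemize}
Indeed, counterexamples for $K=1,2,\dots$ would form an admissible sequence.

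\begin{lemma}\label{L:tang}
Let $w\in\OM_2$ be admissible, and let $e$ be a moderate vector with $\n_2(w)e\simeq0$. Then $\delta_2(w)Dg(w)e\simeq0$.
\end{lemma}

\begin{proof}
For each $N$, \eqref{E:taylor} shows that $w+\lambda\delta_2(w)e\in\OM_2$ when $|\lambda|\leq T^N$. Apply Cauchy's estimate to $g$ on this disc.
\end{proof}

\section{Some general results about discs near the boundary}\label{S:discs}

The normal of a smooth pseudoconvex domain rotates harmonically along an analytic disc in the boundary. This is familiar from the worm domains \cite{DF77}, and the resulting periods were studied in \cite{BF,BS}. We need an approximate version for discs lying near a $C^{1,\alpha}$ boundary.

\subsection{Lifts and holonomy}
Below $m\in\{1,2\}$. The phrase ``near $S$'' means ``on the $T^{-N}$-neighbourhood of $S$, for some $N$''.

\begin{definition}
Let $S\subset\C^m$. A map $\Phi$ is \emph{thin near $S$} if it is holomorphic near $S$ and its values there are admissible points of $\OM$. A \emph{lift} of $\Phi$ is a holomorphic row vector $\eta$ such that $|\eta|$ and $1/|\eta|$ are moderate and
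\[
\eta/|\eta|\simeq\n\circ\Phi .
\]
\end{definition}

We may multiply a lift by a positive constant which is moderate together with its reciprocal. We may also add a negligible constant vector to it. We use these operations freely to normalize the value of a lift at one point.

If $|V|/\delta(\Phi)$ is moderate, then \eqref{E:taylor} gives
\begin{equation}\label{E:move}
\frac{|\eta|\,\delta(\Phi+V)}{\delta(\Phi)}\simeq\frac{|\eta|\,\delta(\Phi)+\re(\eta V)}{\delta(\Phi)} .
\end{equation}
If moreover $\Phi+V$ is thin, then $\eta$ is a lift of $\Phi+V$ as well, because $\n$ is H\"older.

\begin{proposition}\label{P:local}
Let $\Phi:\D^m\to\OM$ be holomorphic with $\Phi(0)$ admissible. Then $\Phi$ has a lift $\eta$ on $c\,\D^m$ with $1/C\leq|\eta|\leq C$, where $c$ and $C$ depend only on $\OM$. On this polydisc, $|\eta|\,\delta\circ\Phi/\delta(\Phi(0))$ differs negligibly from a plurisuperharmonic function.
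\end{proposition}

The proof is given in the Appendix.

Lifts are essentially unique. Let $\eta$ and $\tilde\eta$ be two lifts near a point $a$, and let $\nu$ be the unit vector with $\n(\Phi(a))\nu=1$. Near $a$, the holomorphic function $\log(\tilde\eta\nu/\eta\nu)$ has negligible imaginary part, and hence negligible gradient. Thus, near a convex set of moderate diameter, any two lifts satisfy $\tilde\eta\simeq k\eta$ for a positive constant $k$.

Now let $\Phi$ be thin near an oriented segment $I$ of moderate length. Cut $I$ into moderately many pieces $[a,b]$, each carrying a local lift $\eta$. Define the \emph{holonomy} $\hol(\Phi;I)$ as the product of the ratios $|\eta(b)|/|\eta(a)|$. By uniqueness, it is well defined up to a factor $\simeq1$. Subdividing into moderately many small cells, we also obtain:
\begin{equation}\label{E:flat}
\parbox{0.82\textwidth}{if $\Phi$ is thin near a solid triangle or rectangle of moderate size in $\C^m$, then the product of the holonomies along its oriented sides is $\simeq1$.}
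\end{equation}

\subsection{Heights and transversal fields}

\begin{proposition}\label{P:global}
Let $\Delta$ be a disc of moderate radius, and let $S\subset\Delta$ be a closed disc such that $1/\operatorname{dist}(S,\bdy\Delta)$ is moderate. Let $\Phi:\Delta\to\OM$ be holomorphic, with $\Phi(\zeta_0)$ admissible for some $\zeta_0\in S$. Then $\Phi$ is thin near $S$ and has a lift $\eta$ near $S$. Define the \emph{height}
\[
h=|\eta|\,\delta\circ\Phi/\delta(\Phi(\zeta_0)).
\]
\begin{itemize}
\item[(a)] The functions $h$ and $1/h$ are moderate, and $h$ differs negligibly from a superharmonic function near $S$.
\item[(b)] For $a,b\in S$ we have $h(b)\geq T^{-o(1)}(1-\rho_\Delta(a,b))\,h(a)$.
\item[(c)] There is a moderate holomorphic vector $v$ near $S$ with $\eta v=1$. Its value at $\zeta_0$ may be any moderate $v_0$ with $\eta(\zeta_0)v_0=1$.
\end{itemize}
\end{proposition}

\noindent We call $v$ a \emph{transversal field} for $\eta$.

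\begin{proof}
Assume $\Delta=\D$. We work on $\{|\zeta|\leq1-T^{-N}\}$, with $N$ as large as we please. By Lemma~\ref{L:harnack}, ratios of values of $\delta\circ\Phi$ are moderate there, so $\Phi$ is thin.

By Proposition~\ref{P:local}, each point $a$ is the centre of a hyperbolic disc of fixed radius carrying a lift $\eta_a$ with $|\eta_a(a)|=1$ and $1/C\leq|\eta_a|\leq C$. The radius $[0,a]$ has hyperbolic length $O(\log T)$. Hence $\hol(\Phi;[0,a])$ and its reciprocal are moderate. By \eqref{E:flat}, the lifts $\hol(\Phi;[0,a])\,\eta_a$ differ negligibly on overlaps. Patch them by a partition of unity with moderate derivatives. The result has negligible $\dbar$, which we remove by a Cauchy transform. This gives $\eta$.

(a) Proposition~\ref{P:local} provides superharmonic functions $h_i$ on discs $B_i$ of fixed hyperbolic radius, with $|h_i-h|\leq\epsilon$ for a negligible $\epsilon$. Take cut-off functions $0\leq\chi_i\leq1$, compactly supported in $B_i$ and with moderate second derivatives, such that the sets $\{\chi_i=1\}$ cover our disc. Consider $\min_i(h_i-3\epsilon\chi_i)$, where the minimum at a point is over the $B_i$ containing it. The $i$-th term does not attain the minimum near $\bdy B_i$. So this function becomes superharmonic when a negligible multiple of $|\zeta|^2$ is subtracted.

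(b) On a hyperbolic disc of fixed radius about $a$, Lemma~\ref{L:harnack} gives $h\geq T^{-o(1)}h(a)$. Use (a), and compare with the Green function of $\{|\zeta|<1-T^{-N}\}$ with pole at $a$.

(c) We use the Koszul argument from the corona problem. Put $\phi_i=\overline{\eta_i}/|\eta|^2$, and let $B_{ij}$ be the Cauchy transform of $\phi_i\dbar\phi_j-\phi_j\dbar\phi_i$. Then $v_i=\phi_i+\sum_jB_{ij}\eta_j$ is holomorphic and moderate, and $\eta v=1$. To prescribe the value at $\zeta_0$, replace $v$ by $v+v_0-(\eta v_0)v$.
\end{proof}

\section{Translations along the normals}\label{S:transl}

Let $p\in\bdy\OM_1$, and let $x>0$ be negligible with $\log(1/x)=T^{o(1)}$. We then call $x$ admissible too. Set
\[
Z(t)=p+tx\nu_p,\qquad F=f\circ Z,\qquad z=Z(1),\qquad w=F(1).
\]
Every admissible point $z$ of $\OM_1$ arises in this way.

We consider $t$ in the right half-plane with $|t|$ and $1/\re t$ moderate. There $\delta_1(Z(t))/x\simeq\re t$, and the constant $\n_1(p)$ is a lift of $Z$. Proposition~\ref{P:global} applies to $F$ on arbitrarily large discs of such $t$. Let $\xi$ be the lift of $F$ with $\xi(1)=\n_2(w)$, and put
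\[
h(t)=h_{p,x}(t)=|\xi(t)|\,\delta_2(F(t))/\delta_2(w).
\]
Then $h(1)=1$. For moderate real $a\geq1$, Proposition~\ref{P:global}(b) on a sufficiently large disc gives
\begin{equation}\label{E:margin}
h(t)\geq T^{-o(1)}\,a\,h(a)\,\frac{\re t}{(a+|t|)^2}.
\end{equation}

\subsection{An inequality of Julia type}
By \eqref{E:margin}, $h(t)$ cannot decay much faster than $1/t$ along the real axis. The next lemma applies as soon as this extreme rate is not attained. Its proof varies the disc $F$ while keeping it in $\OM_2$, much as one varies an extremal disc in Lempert's theory \cite{Lempert}.

\begin{lemma}\label{L:julia}
Fix $N\geq1$, and suppose that $a\,h(a)\geq T^{12N}$ for some moderate $a\geq1$. Let $e\in\C^d$ and $s=\n_2(w)e$ satisfy
\[
|e|\leq T^N,\qquad|s|\geq T^{-N},\qquad\re s\geq-T^{-4N}.
\]
Put $G(\lambda)=g(w+\lambda\delta_2(w)e)$. Then
\[
\hol(G;[0,1])\;\delta_1(G(1))\geq(1-T^{-N})\,\delta_1(z).
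\]
\end{lemma}

\begin{proof}
Let $s_+$ be the point of the closed right half-plane nearest to $s$. Define
\begin{gather*}
\eps=T^{-2N},\qquad Y=T^{6N},\qquad b=Y/s_+,\qquad\mu=s-\frac{Y}{1+b},\\
A=a+2|b|,\qquad L=YT^2A^3/\eps^2,\qquad R=T^{6N-2}L .
\end{gather*}
All these numbers are moderate. We have $\re b\geq0$. Since $\mu=s-s_++s_+/(1+b)$, we also have $|\mu|\leq2T^{-4N}$. The function
\[
\sigma(t)=\exp\Big(\frac{1-t}{L}\Big)\Big(\frac{Y}{t+b}+\frac{4\mu}{(1+t)^2}\Big)
\]
satisfies $\sigma(1)=s$. Let $\Delta$ be the closed disc with centre $R+\eps$ and radius $R$. Its $\eps/4$-neighbourhood is contained in
\[
\Pi=\{t:\ \re t>\eps/2,\ \ \re t>|t|^2/(8R)\}.
\]

\noindent{\bf Claim.} $\re\sigma\geq-h/2$ on $\Pi$.

\smallskip
\noindent The term containing $\mu$ is $O(T^{-4N}(1+|t|)^{-2})$. On the other hand, \eqref{E:margin} with $1$ in place of $a$ gives
\[
h(t)\geq\frac{\eps}{2T(1+|t|)^2}.
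\]
So that term is $o(h)$.

Next, $Y/(t+b)$ has positive real part, and the exponential factor has argument $-\im t/L$. Hence the real part of the other term is at least $-2Y|t|/(L|t+b|)$. There are two cases.
\begin{itemize}
\item If $|t|\leq A$, this is at least $-4AY/(\eps L)=-4\eps/(T^2A^2)$, whereas $h(t)\geq\eps/(8TA^2)$.
\item If $|t|\geq A$, it is at least $-4Y/L$, whereas \eqref{E:margin} and the hypothesis give
\[
h(t)\geq\frac{T^{12N-1}\re t}{4|t|^2}\geq\frac{T^{12N-1}}{32R}=\frac{TY}{32L}.
\]
\end{itemize}
The claim follows.\done

Let $v$ be a transversal field for $\xi$ with $v(1)=e/s$. By the claim and \eqref{E:move}, the map
\[
W(t,\lambda)=g\big(F(t)+\lambda\,\delta_2(w)\,\sigma(t)\,v(t)\big)
\]
is defined and thin near $\Delta\times[0,1]$. It satisfies $W(t,0)=Z(t)$ and $W(1,\lambda)=G(\lambda)$.

Where $\re t\geq TL/2$, the function $\sigma$ is bounded by a moderate multiple of $\exp(-T/2)$. Also $\|Dg\|\leq C/\delta_2$ and $1/x=\exp(T^{o(1)})$. Therefore
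\begin{equation}\label{E:far}
\big(W(t,\lambda)-Z(t)\big)/x\simeq0\qquad\text{when }\re t\geq TL/2 .
\end{equation}
In particular, the constant $\n_1(p)$ is a lift of $W$ in that region.

Let $\eta$ be a lift of $W(\cdot,1)$ near $\Delta$ with $|\eta(R)|=1$, and set
\[
H(t)=|\eta(t)|\,\delta_1(W(t,1))/x .
\]
This function is positive, and it differs negligibly from a superharmonic function. By \eqref{E:far} and the uniqueness of lifts, $H(t)\simeq\re t$ on $\Delta\cap\{\re t\geq TL\}$.

On the remaining arc $J=\bdy\Delta\cap\{\re t<TL\}$, write $y=\im t$. Then $|y|\leq\sqrt{2RTL}$ and $\re t\leq\eps+y^2/R$. The harmonic measure $\omega$ of $\Delta$ at $t=1$ is at most $C\,dy/(1+y^2)$ on $J$. Comparing $H$ with $\re t$, we get, up to a negligible error,
\[
1-H(1)\leq\int_J\re t\,d\omega\leq C\big(\eps+\sqrt{TL/R}\big)=o(T^{-N}).
\]

Finally, apply \eqref{E:flat} to $W$ on $[1,R]\times[0,1]$. The sides $\lambda=0$ and $t=R$ have holonomy $\simeq1$. Hence $\hol(G;[0,1])\simeq|\eta(1)|$. Since $\delta_1(z)/x\simeq1$, the estimate for $H(1)$ is the required inequality.
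\end{proof}

\begin{lemma}\label{L:nodip}
If $a\,h(a)\geq T^{156}$ for some moderate $a\geq1$, then $h(T)\geq1/2$.
\end{lemma}

\begin{proof}
Write $w=q+\delta_2(w)\nu_q$ with $q\in\bdy\OM_2$. Let $\tilde h$ be the height defined like $h$, but for the map $g$ and the normal at $q$. Lemma~\ref{L:julia}, with $N=13$ and $e=(T^{13}-1)\nu_q$, gives $\tilde h(T^{13})\geq1/2$.

Thus $T^{13}\tilde h(T^{13})\geq T^{12}$. So Lemma~\ref{L:julia} applies with $N=1$ and the two domains interchanged. Taking $e=(T-1)(x/\delta_1(z))\nu_p$, we obtain $h(T)\geq1/2$.
\end{proof}

\subsection{Untwisted maps}

\begin{definition}
We call $f$ \emph{untwisted} if $|\xi(T)|=T^{o(1)}$ for all $p$ and all admissible $x$.
\end{definition}

\begin{lemma}\label{L:untw}
The map $f$ is untwisted in each of the following cases:
\begin{itemize}
\item[(a)] $\delta_1(z)\|Df(z)\|\to0$ as $z\to\bdy\OM_1$;
\item[(b)] $\OM_2$ has Diederich--Forn\ae ss index one.
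\end{itemize}
\end{lemma}

\begin{proof}
(a) For $t_0\in[1,T]$, the oscillation of $F$ on $\{|t-t_0|<t_0/2\}$ is $o(1)$. Hence so is that of $\n_2\circ F$. Let $\nu$ be the unit vector with $\n_2(F(t_0))\nu=1$. On this disc, $\xi\nu$ has argument $o(1)$ and modulus $(1+o(1))|\xi|$. So $\log|\xi|$ has oscillation $o(1)$ on $\{|t-t_0|<t_0/4\}$. The interval $[1,T]$ is covered by $O(\log T)$ such discs.

(b) Let $v$ be a transversal field for $\xi$, and put $\Lambda=T(1+h(T))$. For each choice of sign, consider
\[
\Phi_\pm(t)=F(t)+\Lambda\,\delta_2(w)\,t^{\pm1}v(t).
\]
By \eqref{E:move}, these maps take values in $\OM_2$, and $\delta_2(\Phi_\pm(T))/\delta_2(\Phi_\pm(1))$ is comparable to $T^{\pm1}/|\xi(T)|$. By Lemma~\ref{L:harnack}, this ratio lies between $T^{-1/\beta-o(1)}$ and $T^{1/\beta+o(1)}$ for every exponent $\beta$ of $\OM_2$. Use both signs and let $\beta\to1$.
\end{proof}

Write $D(x)=\delta_2(f(p+x\nu_p))$. If $f$ is untwisted, then for each fixed integer $k\geq1$,
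\begin{equation}\label{E:hD}
h_{p,x}(T^k)=T^{o(1)}D(T^kx)/D(x).
\end{equation}

\begin{proposition}\label{P:julia}
Suppose that $f$ is untwisted. Then the hypothesis on $h$ in Lemma~\ref{L:julia} holds for every $N$, every $p$ and every admissible $x$. Consequently:
\begin{itemize}
\item[(a)] $h(T)\geq1/2$;
\item[(b)] if $e$ and $1/s$ are moderate and $\re s\simeq0$, where $s=\n_2(w)e$, then
\[
\hol(G;[0,1])\;\delta_1(G(1))\geq(1-\epsilon)\,\delta_1(z)
\]
for a negligible $\epsilon$.
\end{itemize}
\end{proposition}

\begin{proof}
Fix an integer $m\geq160$. Let $Q(x)$ be the statement $D(T^mx)\geq D(x)/T$.

\smallskip
\noindent{\bf Claim.} For admissible $x$, $Q(T^mx)$ implies $Q(x)$.

\smallskip
\noindent Let $y=T^kx$ with $0\leq k<m$. By \eqref{E:margin}, $h_{p,y}(T^{m-k})\geq T^{k-m-o(1)}$. Together with $Q(T^mx)$ and \eqref{E:hD}, this gives
\[
T^{2m-k}\,h_{p,y}(T^{2m-k})\geq T^{m-1-o(1)}\geq T^{156}.
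\]
Lemma~\ref{L:nodip} and \eqref{E:hD} now give $D(Ty)\geq T^{-o(1)}D(y)$. Multiplying these $m$ inequalities yields $Q(x)$.\done

Given an admissible $x$, put $x_j=T^{jm}x$. Let $l$ be the largest index with $x_l\leq x^{\gamma^2/2}$. By \eqref{E:power},
\[
D(x_l)\geq c\,T^{-m/\gamma}x^{\gamma/2}>Cx^\gamma\geq D(x_0).
\]
Hence $Q(x_j)$ holds for some $j<l$. By principle (U), for large $T$ the implication in the claim is valid at all of $x_0,\dots,x_l$ simultaneously. Descending from $j$, we obtain $Q(x)$.

Thus $T^mh(T^m)\geq T^{m-2}$. As $m$ can be arbitrarily large, the first assertion follows. Parts (a) and (b) then follow from Lemmas~\ref{L:nodip} and~\ref{L:julia}.
\end{proof}

\subsection{The two translations almost commute}

\begin{proposition}\label{P:commute}
If $f$ is untwisted, then for all $p$ and all admissible $x$,
\[
\delta_2(w)\,\|Dg(F(1))\|\simeq\delta_2(w)\,\frac{\|Dg(F(T))\|}{|\xi(T)|}.
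\]
\end{proposition}

\begin{proof}
Write $\ell=\delta_2(w)$ and $\nu=\nu_p$. Let $\nu_*$ be the unit vector with $\n_2(w)\nu_*=1$. We first define the commutator of the two translations at $z$.

Put $G(\lambda)=g(w+\lambda\ell\nu_*)$. Let $\eta_G$ be a lift of $G$ near $0$ with $\eta_G(0)\nu=1$, and set
\[
u(\lambda)=\frac{\nu}{\eta_G(\lambda)\nu},\qquad X(t,\lambda)=G(\lambda)+tx\,u(\lambda).
\]
By Lemma~\ref{L:harnack}, $X$ is thin for $|t|,|\lambda|<1/T$. Let $\xi_X$ be a lift of $f\circ X$ with $\xi_X(0,0)=\n_2(w)$. The map $f(X(0,\lambda))=w+\lambda\ell\nu_*$ has a constant lift, so $\xi_X(0,\lambda)\simeq\n_2(w)$. For $|t|,|\lambda|<T^{-2}$ define
\[
V(t,\lambda)=\frac{\xi_X(0,\lambda)\nu_*}{\xi_X(t,\lambda)\nu_*}\,\nu_*,\qquad
\Theta(t,\lambda)=g\big(f(X(t,\lambda))-\lambda\ell\,V(t,\lambda)\big).
\]
Then $\Theta$ is bounded and holomorphic, with $\Theta(0,\lambda)=z$ and $\Theta(t,0)=Z(1+t)$.

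\smallskip
\noindent{\bf Claim 1.} If $\lambda_0=iT^{-k}$ for a fixed $k\geq3$, then $\partial_t\Theta(0,\lambda_0)\simeq0$.

\smallskip
\noindent Let $M$ be a moderate positive integer. Consider a holomorphic map $\Phi:r\D\to\OM_1$ with $1/2\leq r\leq1$ and $\Phi(0)=z$. Let $\eta$ be its lift from Proposition~\ref{P:global}, normalized by $\eta(0)\nu=1$. Suppose that
\begin{equation}\label{E:high}
|\eta|\,\delta_1\circ\Phi\geq\beta x\quad\text{on }\{|\zeta|\leq r-1/(4M)\},\qquad\text{where }\beta\geq3/4 .
\end{equation}
We shall construct a map $\widetilde\Phi$ of the same kind on $(r-1/(2M))\D$. It will satisfy the corresponding inequality with $\beta$ decreased negligibly, and also
\begin{equation}\label{E:incr}
\widetilde\Phi'(0)\simeq\Phi'(0)-\tfrac12\,\partial_t\Theta(0,\lambda_0).
\end{equation}

The construction consists of four moves, and we shrink the radius by $1/(16M)$ at each:
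\begin{align*}
\Phi^1&=\Phi+\tfrac12x\zeta\,u^0,&\Phi^2&=g(f\circ\Phi^1+\lambda_0\ell\,v^1),\\
\Phi^3&=\Phi^2-\tfrac12x\zeta\,u^2,&\widetilde\Phi&=g(f\circ\Phi^3-\lambda_0\ell\,v^3).
\end{align*}
The lifts and transversal fields are chosen as follows.
\[
\begin{array}{c|l|l}
\text{disc}&\text{lift}&\text{transversal field}\\\hline
\Phi&\eta&u^0,\quad u^0(0)=\nu\\
f\circ\Phi^1&\xi^1,\quad\xi^1(0)=\n_2(w)&v^1,\quad v^1(0)=\nu_*\\
\Phi^2&\eta^2,\quad\eta^2(0)=\eta_G(\lambda_0)&u^2,\quad u^2(0)=u(\lambda_0)\\
f\circ\Phi^3&\xi^3,\quad\xi^3(0)=\n_2(w)&v^3,\quad v^3(0)=\nu_*
\end{array}
\]
The centres are $\Phi^1(0)=z$, $\Phi^2(0)=\Phi^3(0)=G(\lambda_0)$ and $\widetilde\Phi(0)=z$.

We check that the moves are defined, and follow the heights. Negligible errors are omitted in the next three inequalities. By \eqref{E:move}, $\eta$ is a lift of $\Phi^1$, and
\[
|\eta|\,\delta_1\circ\Phi^1/x\geq\beta+\tfrac12\re\zeta .
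\]
The number $\xi^1(\lambda_0v^1)=\lambda_0$ is purely imaginary. So, by \eqref{E:move}, the map
\[
(\zeta,\lambda)\mapsto g\big(f(\Phi^1(\zeta))+\lambda\lambda_0\ell\,v^1(\zeta)\big)
\]
is defined and thin for $\lambda$ near $[0,1]$. By \eqref{E:flat} and the normalization of $\eta^2$, its holonomy along $\{\zeta\}\times[0,1]$ is $\simeq|\eta^2(\zeta)|/|\eta(\zeta)|$. Proposition~\ref{P:julia}(b), applied at the point $\Phi^1(\zeta)$, therefore gives
\[
|\eta^2|\,\delta_1\circ\Phi^2/x\geq\beta+\tfrac12\re\zeta .
\]
By \eqref{E:move} again, $\eta^2$ is a lift of $\Phi^3$, and
\[
|\eta^2|\,\delta_1\circ\Phi^3/x\geq\beta .
\]
The fourth move is treated like the second. At $\zeta=0$ it retraces the segment of the second move, so its holonomy there is $1/|\eta_G(\lambda_0)|$. This proves \eqref{E:high} for $\widetilde\Phi$, with a negligible loss in $\beta$.

We turn to \eqref{E:incr}. The chain rule gives
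\begin{align*}
\widetilde\Phi'(0)&=\Phi'(0)+\tfrac12x\nu-Dg(w)\Big[\tfrac12x\,Df(G(\lambda_0))u(\lambda_0)-\lambda_0\ell\,(v^1-v^3)'(0)\Big],\\
\partial_t\Theta(0,\lambda_0)&=Dg(w)\Big[x\,Df(G(\lambda_0))u(\lambda_0)-\lambda_0\ell\,\partial_tV(0,\lambda_0)\Big].
\end{align*}
As $x$ is negligible, Lemma~\ref{L:tang} reduces \eqref{E:incr} to
\begin{equation}\label{E:normal}
\n_2(w)\,(v^1-v^3)'(0)\simeq\tfrac12\,\n_2(w)\,\partial_tV(0,\lambda_0).
\end{equation}
Let $\Xi(\zeta,t)$ be a lift of $f(\Phi^2(\zeta)+tx\,u^2(\zeta))$ near $(0,0)$, with $\Xi(0,0)=\n_2(w)$. Note that $\xi^1$ is also a lift of $f\circ\Phi^2$. By the uniqueness of lifts,
\[
\Xi(\zeta,0)\simeq\xi^1(\zeta),\qquad\Xi(\zeta,-\zeta/2)\simeq\xi^3(\zeta),\qquad\Xi(0,t)\simeq\xi_X(t,\lambda_0).
\]
By Cauchy's estimates, these relations may be differentiated at the origin. Now differentiate $\xi^1v^1=\xi^3v^3=1$, and use the fact that $\xi_XV$ does not depend on $t$. Both sides of \eqref{E:normal} turn out to be $\simeq-\frac12\partial_t\Xi(0,0)\nu_*$. This proves \eqref{E:incr}.

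For a given $M$, the errors above are uniformly negligible over all discs $\Phi$ under consideration; see Section~\ref{SS:asy}. Start from the constant disc $\Phi\equiv z$, for which $r=1$ and $\beta\simeq1$. We can repeat the construction $M$ times, since $\beta$ stays $\simeq1$. We arrive at a holomorphic map $\frac12\D\to\OM_1$ whose derivative at $0$ is $\simeq-\frac M2\partial_t\Theta(0,\lambda_0)$. As $\OM_1$ is bounded, $|\partial_t\Theta(0,\lambda_0)|\leq C/M$. Since $M$ was an arbitrary moderate integer, Claim~1 follows.\done

Let $v$ be a transversal field for $\xi$ near $[1,T]$, and put $P(t)=\ell\,Dg(F(t))v(t)$.

\smallskip
\noindent{\bf Claim 2.} $P'\simeq0$ on $[1,T]$.

\smallskip
\noindent By Cauchy's estimates,
\[
\partial_t\Theta(0,\lambda_0)=x\nu+\lambda_0\,\partial_t\partial_\lambda\Theta(0,0)+O(T^6|\lambda_0|^2).
\]
So Claim~1 gives $\partial_t\partial_\lambda\Theta(0,0)=O(T^{6-k})$ for every $k$. Thus this vector is negligible. Differentiating the identity $X=g(f\circ\Theta+\lambda\ell V)$ in $\lambda$ and then in $t$, we get
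\[
x\,u'(0)=\partial_t\partial_\lambda\Theta(0,0)+\frac{d}{dt}\Big|_{t=0}\,\ell\,Dg(F(1+t))\,V(t,0).
\]
Hence the last term is negligible. By Lemma~\ref{L:tang}, $\ell\,Dg(F(1+t))V(t,0)\simeq P(1+t)$ near $t=0$. Therefore $P'(1)\simeq0$.

For $t_0\in[1,T]$, replacing $x$ by $t_0x$ changes $P$ and the variable $t$ only by constant factors that are moderate together with their reciprocals. So $P'(t_0)\simeq0$, uniformly in $t_0$.\done

Claim~2 gives $P(1)\simeq P(T)$. For a unit vector $e$, apply Lemma~\ref{L:tang} to $e-(\xi(t)e)v(t)$. This yields $\ell\,Dg(F(t))e\simeq(\xi(t)e)P(t)$. Hence $\ell\,\|Dg(F(t))\|\simeq|\xi(t)|\,|P(t)|$, and the proposition follows.
\end{proof}

\section{Extension of biholomorphisms}\label{S:ext}

\begin{theorem}\label{T:holder}
If $f$ is untwisted, then $g=f^{-1}$ is H\"older continuous on $\OM_2$.
\end{theorem}

\begin{proof}
For $p\in\bdy\OM_1$, put $E(x)=D(x)\,\|Dg(f(p+x\nu_p))\|$. Cauchy's estimates give $E\leq C$.

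Apply principle (U) to Propositions~\ref{P:julia}(a) and~\ref{P:commute}, with $\kappa=|\xi(T)|$. We obtain a constant $K$, independent of $p$, with the following property. Whenever $T\geq K$ and $K\log T\leq\log(1/x)\leq T^{1/K}$, there is a number $\kappa\geq T^{-\gamma/4}$ such that
\begin{equation}\label{E:step}
q:=\frac{D(x)}{\kappa\,D(Tx)}\leq2,\qquad E(x)\leq q\,E(Tx)+\frac1T .
\end{equation}

The asymptotic conventions are no longer needed. Fix an integer $k\geq2K/\gamma^2$. For small $x$, define $T$ by $T^kx=x^{\gamma^2/2}$. Then \eqref{E:step} applies at each of $x,Tx,\dots,T^{k-1}x$. Iterating it, and using \eqref{E:power} together with $T^k\leq1/x$, we find
\[
E(x)\leq C\,T^{k\gamma/4}\frac{D(x)}{D(T^kx)}+\frac{2^k}{T}\leq Cx^{\gamma/4}+2^kx^{1/(2k)} .
\]

So $\delta_2(f(z))\,\|Dg(f(z))\|\leq C\delta_1(z)^c$ on $\OM_1$ for some $c>0$. By \eqref{E:power}, this gives $\|Dg\|\leq C\delta_2^{\,c\gamma-1}$ on $\OM_2$. The Hardy--Littlewood lemma for Lipschitz domains completes the proof.
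\end{proof}

Suppose now that $f$ is untwisted. Then $g$ is H\"older, so $\delta_2\|Dg\|\to0$ at $\bdy\OM_2$. By Lemma~\ref{L:untw}(a), $g$ is untwisted. Theorem~\ref{T:holder} then shows that $f$ is H\"older too. The extensions of $f$ and $g$ are mutually inverse. Thus:
\begin{equation}\label{E:concl}
\text{an untwisted $f$ extends to a bi-H\"older homeomorphism.}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{T:equiv}]
Clearly (a) implies (b). Cauchy's estimates and uniform continuity show that (b) implies (c). Finally, (c) implies (a) by Lemma~\ref{L:untw}(a) and \eqref{E:concl}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Replacing $f$ by its inverse if necessary, we may assume that the hypothesis concerns $\OM_2$. In case (iii), use Lemma~\ref{L:untw}(b) and \eqref{E:concl}.

In case (ii), we verify condition (c) of Theorem~\ref{T:equiv}. If it fails, there are points $z_j\to\bdy\OM_1$ and unit vectors $e_j$ such that the discs $\zeta\mapsto f(z_j+\zeta\delta_1(z_j)e_j)$ have derivatives at $0$ bounded away from zero. A subsequence converges to a nonconstant holomorphic map. By \eqref{E:power}, it takes values in $\bdy\OM_2$, contrary to (ii).

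It remains to see that (i) implies (ii). Let $\varphi$ be an analytic disc in $\bdy\OM_2$. After restricting and reparametrizing, we may assume that $\varphi(0)\neq\varphi(\tanh1)$. We may also assume that $\varphi+\eps\nu$ maps $\D$ into $\OM_2$ for a fixed vector $\nu$ and all small $\eps>0$. The curves $t\mapsto\varphi(\tanh t)+\eps\nu$, $0\leq t\leq1$, have speed at most $1$. So they are $(1,1)$-almost-geodesics. As $\eps\to0$, they leave every compact set, while their endpoints converge to distinct boundary points. Hence $\OM_2$ is not a weak visibility domain.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:inv}]
If one of the domains has any of the three properties, then $f$ is a homeomorphism of the closures by Theorem~\ref{T:main}. It preserves almost-geodesics, so it preserves both kinds of visibility. If $\varphi$ is a small analytic disc in $\bdy\OM_1$, then $f\circ\varphi$ is the uniform limit of the maps $f(\varphi+\eps\nu)$. It is therefore an analytic disc in $\bdy\OM_2$. The same applies to $g$.
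\end{proof}

\subsection{Comparison with earlier extension results}
The earlier results closest to Theorem~\ref{T:main} fall into three groups.

The first group uses a quantitative lower bound for the Kobayashi metric of the target. This includes the theorem of Diederich and Forn\ae ss \cite{DF79}, Khanh's result for certain domains of infinite type \cite{Khanh}, and the recent bi-H\"older estimates of \cite{QI}. For real-analytic boundaries, Edigarian \cite{Edigarian2} has recently removed the pseudoconvexity assumption. Theorem~\ref{T:main} needs no rate of growth for the metric.

The second group pairs visibility of the target with Gromov hyperbolicity, or a related metric property, of the source; see \cite{BZ,BNT}, and \cite{CGMS} for the planar case. Theorem~\ref{T:main} imposes no metric condition on the second domain.

The third group concerns convex domains. The result with the same regularity as ours is the following.

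\begin{result}[Zimmer \cite{Zimmer}]
Let $\OM_1$ and $\OM_2$ be bounded convex domains with $C^{1,\alpha}$ boundaries, and let $\OM_2$ be $\C$-strictly convex. Then every Kobayashi isometric embedding $\OM_1\to\OM_2$ extends continuously to $\overline{\OM}_1$.
\end{result}

\noindent Maitra \cite{Maitra} weakened the regularity to a Dini condition. Nikolov \cite{Nikolov} showed that every bounded $\C$-strictly convex domain is visible. For biholomorphisms of $C^{1,\alpha}$ domains, Theorem~\ref{T:main} replaces convexity by pseudoconvexity and gives a stronger conclusion.

Several of the results above cover proper maps or quasi-isometries, which we do not treat. Our proof uses pseudoconvexity in an essential way, and it does not give an optimal H\"older exponent. It also does not decide whether $f$ is continuous when both boundaries contain analytic discs and neither domain has Diederich--Forn\ae ss index one.

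\section{Examples}\label{S:ex}

\begin{example}
Let $u\in C^{1,\alpha}(\C)$ be real valued. Suppose that $U=u-\log(1-|z|^2)$ is subharmonic on $\D$ and is not harmonic on any nonempty open set. Then
\[
\OM=\{(z,w)\in\C^2:\ |z|^2+|w|^2e^{u(z)}<1\}
\]
is bounded and pseudoconvex, with $C^{1,\alpha}$ boundary. Along an analytic disc in $\bdy\OM$, the coordinate $z$ would be nonconstant and $U(z)=-2\log|w|$ would be harmonic. So there is no such disc, and Theorem~\ref{T:main} applies to every biholomorphism from $\OM$ onto a bounded $C^{1,\alpha}$ domain.

The Laplacian of $U$ may vanish arbitrarily fast on any nowhere dense compact subset of $\D$. Sibony \cite{Sibony} used Hartogs domains of this kind to show that a boundary without analytic discs need not be $B$-regular.
\end{example}

\begin{example}
Convex domains, and domains with a plurisubharmonic defining function, have exponent $1$. So Theorem~\ref{T:main} applies to them whenever the boundary is $C^{1,\alpha}$, even if it contains analytic discs. In particular, it applies to Edigarian's smoothly bounded domain in $\C^3$ \cite{Edigarian1}, which has a plurisubharmonic defining function but is not Kobayashi complete.
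\end{example}

\section{Appendix: existence of local lifts}

\begin{proof}[Proof of Proposition~\ref{P:local}]
We repeatedly shrink the polydisc by a fixed factor and rescale. Since $\OM$ is bounded, we may assume that $\Phi$ is holomorphic on a neighbourhood of $\overline{\D}{}^m$ with bounded derivative, and that $|\n\circ\Phi-\n(\Phi(0))|\leq1/100$. By Lemma~\ref{L:harnack},
\[
\delta_*:=\max\,\delta\circ\Phi=T^{o(1)}\delta(\Phi(0)).
\]
Let $\nu_0$ be the unit vector with $\n(\Phi(0))\nu_0=1$. Let $\nu(\zeta)$ be any complex affine map with $|\nu-\nu_0|\leq1/100$ on the polydisc. Put $a=(\n\circ\Phi)\nu$ and $\theta=\arg a$, so that $|\theta|\leq1/10$.

The open set $\{(\zeta,\tau)\in\D^m\times\C:\Phi(\zeta)+\tau\nu(\zeta)\in\OM\}$ is pseudoconvex. Let $r(\zeta,\tau)$ be the distance from $\tau$ to the complement of its fibre over $\zeta$. By Hartogs' theorem, $-\log r$ is plurisubharmonic. For small $\tau$ with $|\tau|\geq\delta_*$ and $|\arg\tau|\leq1/2$, \eqref{E:taylor} gives
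\begin{equation}\label{E:fibre}
|a|\,r(\zeta,\tau)=\delta(\Phi(\zeta))+\re(a\tau)+O(|\tau|^{1+\alpha}).
\end{equation}

Call a function \emph{almost harmonic} if, on every complex affine disc in $\overline{\D}{}^m$, it differs negligibly from the Poisson extension of its boundary values.

\smallskip
\noindent{\bf Claim 1.} $\theta$ is almost harmonic.

\smallskip
\noindent On an affine disc, let $\psi$ be holomorphic, with $\im\psi=-\theta$ on the boundary and $\re\psi=0$ at the centre. Since $\theta$ has bounded H\"older norm, $\psi$ is continuous up to the boundary and uniformly bounded. Put $\tau=\delta_*^{1/2}e^\psi$. By \eqref{E:fibre}, the subharmonic function $\log|\tau|-\log r(\zeta,\tau)$ equals
\[
-\log\cos(\theta+\im\psi)+O(\delta_*^{\alpha/2}).
\]
The first term vanishes on the boundary. The maximum principle gives $\theta+\im\psi=O(\delta_*^{\alpha/4})$ on the disc.\done

Let $\tilde\theta$ be the iterated Poisson extension of $\theta$ from the torus. Then $\tilde\theta\simeq\theta$. On a smaller polydisc, $\tilde\theta$ has bounded derivatives of each order, and it has the mean value property on affine discs up to a negligible error. So $\partial\dbar\tilde\theta$ is negligible there, together with its derivatives. After a further shrinking, the $\partial\dbar$-lemma gives a bounded holomorphic $\psi$ with $\theta\simeq-\im\psi$. From now on, $a$, $\theta$, $\psi$ and $r$ refer to the choice $\nu\equiv\nu_0$.

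\smallskip
\noindent{\bf Claim 2.} On a smaller polydisc, the row vector $(\n\circ\Phi)/a$ differs negligibly from a holomorphic one.

\smallskip
\noindent Let $v$ be a unit vector, and put $q=(\n\circ\Phi)v/a$. Apply Claim~1 to $\nu=\nu_0+e^{i\phi}v/100$, and subtract $\theta$. This shows that $\im\log(1+e^{i\phi}q/100)$ is almost harmonic, uniformly in the real parameter $\phi$. Its first Fourier coefficient in $\phi$ is $q/(200i)$. Hence $q$ is almost harmonic.

The choice $\nu=\nu_0+e^{i\phi}\zeta_jv/100$ shows in the same way that $\zeta_jq$ is almost harmonic. Let $\tilde q\simeq q$ be the iterated Poisson extension of $q$. As before, on a smaller polydisc,
\[
\dbar_j\tilde q=\partial_j\dbar_j(\zeta_j\tilde q)\simeq0\qquad\text{for each }j .
\]
Solving this $\dbar$-equation proves the claim.\done

Let $\eta$ be $e^{-\psi}$ times the holomorphic row vector from Claim~2. Then $\n\circ\Phi\simeq ae^\psi\eta$, and $ae^\psi\simeq|ae^\psi|$. So $\eta$ is a lift. Its norm $|\eta|\simeq1/|ae^\psi|$ is bounded above and below.

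Finally, let $\epsilon\geq\delta_*$ be a negligible bound for $|\theta+\im\psi|$, and put $\Lambda=\epsilon^{-\alpha/4}$. Taking $\tau=\Lambda\delta_*e^\psi$ in \eqref{E:fibre}, we obtain
\[
\Lambda\log\frac{r(\zeta,\Lambda\delta_*e^\psi)}{\Lambda\delta_*|e^\psi|}
=\frac{\delta\circ\Phi}{\delta_*|ae^\psi|}+O\big(\Lambda^{-1}+\Lambda\epsilon^{\alpha/2}\big).
\]
The left side is plurisuperharmonic and the error is negligible. Multiplying by $\delta_*/\delta(\Phi(0))=T^{o(1)}$ completes the proof.
\end{proof}

\end{document}
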